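\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Absence of collisions in a two dimensional viscous fluid]{On the absence of collisions between rigid bodies in a two dimensional viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finitely many rigid bodies in a bounded plane container filled with an incompressible Navier--Stokes fluid, with the no-slip condition. We prove that, if the boundaries are of class $C^3$, no body can touch another body or the wall in finite time. There is no restriction on the shapes or on the size of the data. Hence finite energy solutions are global and strong for positive times, and they are unique if the force is Lipschitz. Without force, the distances stay bounded below for all times. The proof compares the flow with a limit problem, the \textit{Welded Problem}, in which the thin layers of fluid between the solids have zero thickness. We also show that for every $\alpha<1$ a collision can occur in a container of class $C^{1,\alpha}$.
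\end{abstract}

\maketitle

\section{Introduction}

This paper concerns rigid bodies which move freely in a plane container filled with a viscous incompressible fluid. Two solids that approach each other trap a thin layer of fluid. We ask whether this layer can break in finite time, that is, whether the solids can collide.

The theory of this system depends on the answer. Weak solutions exist up to the first collision \cite{DE} and can be continued beyond it \cite{SST}. Strong solvability \cite{Ta} and uniqueness \cite{GS}, however, hold only while the solids stay apart. Lubrication theory suggests that smooth solids never touch (cf. \cite{CB}), and this has been proved in special geometries. Hesla \cite{He} and Hillairet \cite{Hi} treated a disc near a wall, Sabbagh \cite{Sa} several discs in the whole plane, and Bonheure, Hillairet, Patriarca and Sperone \cite{BHPS} an ellipse in a straight channel. G\'erard-Varet and Hillairet \cite{GH} studied the symmetric fall of a body with a tip $|x|^{1+\alpha}$ onto a flat wall, and found a collision exactly when $\alpha<1/2$. These works use test functions adapted to the particular gap. In three dimensions the general statement is false: Hillairet and Takahashi \cite{HT} found a ball which grazes its container in finite time. To our knowledge, the question for general plane shapes has remained open.

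We prove that in two dimensions there are no collisions, for any number of bodies of class $C^3$, any bounded container of class $C^3$, any initial velocity of finite energy and any square integrable force (Theorem \ref{main}). The bodies need not be convex, and many gaps may be closing at once. If there is no force, contact does not occur in infinite time either. Some regularity of second order is necessary, since the result fails in $C^{1,\alpha}$ for every $\alpha<1$ (Proposition \ref{rough}).

The question of whether a layer can break also arises in the work of Pernas-Casta\~no and Vel\'azquez \cite{PV} on a thin layer of one viscous fluid inside another. They approximate the flow by a limit problem in which the layer has no thickness. The thickness then satisfies a linear homogeneous equation, so it cannot vanish while the limit flow is regular. Their derivation uses formal expansions. Our argument resembles this scheme but uses none of their results.

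Suppose that a first collision takes place at time $T$. The thickness $h$ of each layer and the flux $q$ along it satisfy
\[
\partial_th+\partial_xq=0 .
\]
From this equation we deduce that all the contacts at time $T$ are exactly quadratic. We measure the layers at a time $t_0<T$ by
\[
\lambda=\int_{t_0}^TN(t)\,dt,
\]
where $N^2$ is the lubrication dissipation of the relative motions. After time $t_0$ the gaps are $O(\lambda^4)$ and the relative displacements are $O(\lambda^2)$. Our limit problem, the \textit{Welded Problem}, is obtained by joining the colliding solids rigidly. We show that it approximates the flow with an error $O(\lambda)$ in the energy norm. Welded solids have no relative motion, so this error controls $N$. We arrive at an inequality which is linear in $\lambda$:
\[
\lambda\le C\,(T-t_0)^{1/2}\big(\|\nabla u(t_0)\|_{L^2}+\|f\|_{L^2L^2}\big)\,\lambda .
\]
Here $u$ is the velocity and $f$ the force. Since $\lambda>0$, this contradicts the finiteness of the total dissipation.

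Several of our tools are known. Bounds for the relative velocity in terms of the gap are due to Starovoitov \cite{St} (see also \cite{FT}). The change of variables which freezes the solids is used in \cite{Ta}. The comparison with the Welded Problem is modelled on error estimates for Galerkin methods, including the Aubin--Nitsche duality argument (cf. \cite{Th}). The proof of uniqueness follows \cite{GS}.

The paper is organized as follows. Section \ref{S2} describes the problem and proves estimates for the Stokes system between touching solids. In Section \ref{S3} we study the thickness equation and formulate the Welded Problem. Section \ref{S4} contains the main theorem, its proof and the example.

\section{Description of the problem and preliminary estimates}\label{S2}

Let $\Omega\subset\R^2$ be a bounded connected open set with $C^3$ boundary. It contains finitely many moving bodies, each the closure of a connected open set with $C^3$ boundary. We regard the components of $\R^2\setminus\Omega$ as additional bodies, which are fixed. All the bodies are denoted by $S_i(t)$. We write $d(t)$ for the least distance between two of them, and we assume that $d(0)>0$.

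We put $\nabla^\perp=(\partial_2,-\partial_1)$, and we call $\psi$ a stream function of $\nabla^\perp\psi$. A field $\xi$ is \textit{rigid} if its stream functions have the form
\begin{equation}\label{Pi}
\Pi(x)=c_0+c_1x_1+c_2x_2+\tfrac{\omega}{2}|x|^2 .
\end{equation}
We write $|\xi|=|c_1|+|c_2|+|\omega|$. The body $S_i(t)$ moves with a rigid velocity field $\xi_i(t)$, which is zero for the fixed bodies. The density $\rho$ equals $1$ in the fluid and a constant $\rho_i>0$ in each moving body. The viscosity is $\mu>0$. We set $u=\xi_i$ on $S_i(t)$ and
\[
D=\partial_t+u\cdot\nabla,\qquad \sigma=\mu(\nabla u+\nabla u^T)-pI .
\]
The velocity is continuous across the boundaries, and the equations are
\begin{align}
&Du-\dv\sigma=f,\qquad \dv u=0\qquad\text{in the fluid},\label{NS}\\
&\int_{S_i(t)}\rho_i(Du-f)\cdot\xi\,dx=\int_{\partial S_i(t)}\sigma n\cdot\xi\,ds\qquad\text{for every rigid }\xi .\label{Newton}
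\end{align}
Equation \eqref{Newton} is imposed on the moving bodies, and $n$ is their outer normal.

We denote by $\|\cdot\|$ and $(\cdot,\cdot)$ the norm and product of $L^2(\Omega)$. Let
\begin{gather*}
V=\{\phi\in H^1(\R^2;\R^2):\ \dv\phi=0,\ \phi=0\text{ outside }\Omega\},\qquad a(v,\phi)=\mu(\nabla v,\nabla\phi),\\
V(t)=\{\phi\in V:\ \phi\text{ equals a rigid field }\xi_i[\phi]\text{ on each }S_i(t)\},
\end{gather*}
and let $H(t)$ be the closure of $V(t)$ in $L^2$. On $V$ we also have $a(v,\phi)=\mu(\nabla v+\nabla v^T,\nabla\phi)$. We shall use freely that
\[
|\xi_i[\phi]|\le C\|\phi\|\le C\|\nabla\phi\|,\qquad \|\phi\|_{L^4}^2\le C\|\phi\|\|\nabla\phi\| .
\]
The data are $u_0\in H(0)$ and $f\in L^2_{loc}([0,\infty);L^2(\Omega))$.

\begin{defi}\label{weak}
A \textit{weak solution} on $[0,T)$ consists of locally Lipschitz rigid motions, with $d(t)>0$ for $t<T$, and a field $u$ with the following properties. It belongs to $L^\infty(0,T';L^2)\cap L^2(0,T';V)$ for every finite $T'\le T$, it equals $\xi_i(t)$ on $S_i(t)$, and
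\begin{equation}\label{weakform}
\int_0^T\big[(\rho u,D\phi)-a(u,\phi)+(\rho f,\phi)\big]dt=-(\rho(0)u_0,\phi(0))
\end{equation}
for all $\phi\in H^1(0,T;L^2)\cap L^\infty(0,T;V)$ which vanish near $T$ and satisfy $\phi(t)\in V(t)$.
\end{defi}

We use the following known result \cite{DE,SST}: for all such data there is a weak solution on some interval $[0,T)$, where either $T=\infty$ or $d(t)\to0$ as $t\to T$. Notice also that $\partial_t\rho+\dv(\rho u)=0$. Hence
\begin{equation}\label{transport}
\frac{d}{dt}(\rho v,\phi)=(\rho Dv,\phi)+(\rho v,D\phi)\qquad\text{for }v,\phi\in H^1_tL^2\cap L^\infty_tV .
\end{equation}

The $\delta$-neighbourhood of a set $S$ is denoted by $S^\delta$.

\begin{lem}\label{strip}
Let $S$ be one of the bodies, let $\delta$ be small and let $1\le r<\infty$.
\begin{itemize}
\item[a)] If $\phi\in V$, then $\|\phi\|_{L^2(S^\delta\setminus S)}\le C\delta^{1/2}\|\nabla\phi\|$.
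\item[b)] If $\phi\in W^{1,r}_{loc}$ vanishes on $S$, then $\|\phi\|_{L^r(S^\delta)}\le C\delta\|\nabla\phi\|_{L^r(S^\delta)}$.
\item[c)] If $\phi\in H^1_{loc}$ vanishes on $S\setminus(\partial S)^\delta$, then $\|\phi\|_{L^2(S)}+\|\phi\|_{L^2(\partial S)}\le C\delta^{1/2}\|\nabla\phi\|_{L^2(S)}$.
\end{itemize}
\end{lem}
\begin{proof}
For a), apply the trace theorem on the curves parallel to $\partial S$. For b) and c), integrate along the normals to $\partial S$, starting from the set where $\phi$ vanishes.
\end{proof}

In the rest of this section the bodies are at rest. They have disjoint interiors, but they may touch. At a contact point $P\in S_i\cap S_j$ the outer normals are opposite, and no third body contains $P$. We choose Cartesian coordinates $(x,y)$ centred at $P$ such that, in a small square $|x|,|y|\le R$ which meets no other body,
\begin{equation}\label{chart}
S_i=\{y\le\eta(x)\},\qquad S_j=\{y\ge\eta(x)+h_*(x)\} .
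\end{equation}
Here $h_*\ge0$, and $\eta$, $\eta'$, $h_*$, $h_*'$ vanish at $0$. The contact is \textit{quadratic} if $h_*''(0)>0$. In that case we take $R$ so small that $h_*''\ge c>0$, and then $h_*$ is comparable to $x^2$.

Assume that all the contacts are quadratic. They are then isolated, so there are finitely many. Let $K$ be the union of the bodies and let $F=\R^2\setminus K$. We call the components $K_k$ of $K$ \textit{clusters}, and we define
\[
W=\{\phi\in V:\ \phi\text{ equals a single rigid field on each cluster}\} .
\]
Fix smooth functions $\zeta_k$ with disjoint supports such that $\zeta_k=1$ on a neighbourhood of $K_k$. If $\xi$ is rigid, with stream function $\Pi$ normalized by $c_0=0$, we put $E_k\xi=\nabla^\perp(\zeta_k\Pi)$. For a cluster that contains a fixed body we only use $\xi=0$. Thus $E_k\xi$ is a smooth element of $W$.

The following trace inequality is the borderline case for domains with cusps (cf. \cite{NT}).

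\begin{lem}\label{trace}
Assume that all the contacts are quadratic, and let $\varrho$ be the minimum of $1$ and the squared distance to the set of contact points. Let $p\in H^1_{loc}(F)$ with $\nabla p\in L^2(F)$. After subtracting from $p$ a suitable constant on each component of $F$, we have
\[
\|\varrho^{-1/2}p\|_{L^2(F)}+\|p\|_{L^2(\partial F)}\le C\|\nabla p\|_{L^2(F)} .
\]
Without this subtraction, the same bound holds with $\|p\|_{H^1(F)}$ on the right.
\end{lem}
\begin{proof}
Removing from $F$ the tips $|x|\le R/2$ of the cusps leaves finitely many Lipschitz domains, one in each component of $F$. There we use the usual Poincar\'e and trace inequalities. In a cusp $0<x<R$ we set $p_\theta(x)=p(x,\eta(x)+\theta h_*(x))$ for $0\le\theta\le1$. Hardy's inequality gives
\[
\int_0^Rp_\theta^2\,dx\le C\int_0^Rx^2|p_\theta'|^2dx+C\int_{R/2}^Rp_\theta^2\,dx .
\]
We integrate in $\theta$. The area element is $h_*\,dx\,d\theta$, and both $h_*$ and $\varrho$ are comparable to $x^2$. This gives the bound for $\varrho^{-1/2}p$. The bound for the traces $p_0$ and $p_1$ follows, because $|p_0-p_\theta|^2+|p_1-p_\theta|^2\le h_*\int|\partial_yp|^2dy$.
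\end{proof}

\begin{prop}\label{stokes}
Assume that all the contacts are quadratic. Let $g\in L^2(\Omega)$, and let $w\in W$ satisfy $a(w,\phi)=(g,\phi)$ for all $\phi\in W$. Then $-\mu\Delta w+\nabla p=g$ in $F$ for some $p$, and for small $\delta$ we have
\begin{gather}
\|\nabla^2w\|_{L^2(F)}+\|\nabla p\|_{L^2(F)}\le C\|g\|,\qquad \|\nabla w\|_{L^4}^2\le C\|\nabla w\|\|g\|,\label{st1}\\
\|\nabla w\|_{L^2(K^\delta\setminus K)}\le C\delta^{1/2}\|g\|,\label{st2}\\
|a(w,\phi)-(g,\phi)|\le C\|g\|\big(\|\phi\|_{L^2(K)}+\|\phi\|_{L^2(\partial F)}\big)\qquad\text{for all }\phi\in V.\label{st3}
\end{gather}
The constants are uniform under small rigid displacements of the clusters.
\end{prop}
\begin{proof}
Clearly $\|\nabla w\|\le C\|g\|$. Let $\bar\xi_k$ be the value of $w$ on $K_k$, and put $z=w-\sum E_k\bar\xi_k$. The subtracted field is bounded in $C^2$ by $C\|\nabla w\|$, so it suffices to prove \eqref{st1} and \eqref{st2} for $z$. The field $z$ vanishes on $K$. It satisfies $a(z,\phi)=(\tilde g,\phi)$ for all $\phi\in V$ vanishing on $K$, where $\|\tilde g\|\le C\|g\|$. The pressure is given by de Rham's theorem.

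We first prove that
\begin{equation}\label{weighted}
\|\varrho^{-1}\nabla z\|+\|\varrho^{-2}z\|\le C\|g\| .
\end{equation}
Only a neighbourhood of a contact point has to be considered. The stream function $\psi$ of $z$ is continuous, and it is constant on each of the two bodies. Since they touch, we may assume that it vanishes on both. On each vertical segment of the cusps, Poincar\'e's inequality gives
\begin{equation}\label{vertical}
\int\big(x^{-8}\psi^2+x^{-4}|\nabla\psi|^2\big)dy\le C\int|\nabla^2\psi|^2dy .
\end{equation}
Let $m(x)=\vartheta(x)/(x^2+\epsilon)$, where $\vartheta\in C_c^\infty(-R,R)$ equals $1$ for $|x|\le R/2$. On that interval $|m^{(l)}|\le C|x|^{-l}m$ for $l=1,2$, uniformly in $\epsilon$. We test the equation with $\nabla^\perp(m^2\psi)$, extended by zero outside the square. Using \eqref{vertical} and $x^2m\le C$, we find
\[
\mu\int m^2|\nabla^2\psi|^2\le C\int|x|\,m^2|\nabla^2\psi|^2+C\|g\|\,\|m\nabla^2\psi\|+C\|g\|^2 .
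\]
The part of the first integral on the right where $C|x|\le\mu/2$ is absorbed on the left. The remaining part is at most $C\|g\|^2$. Letting $\epsilon\to0$ and using \eqref{vertical} once more, we obtain \eqref{weighted}.

Next we cover $\overline F$, with the contact points removed, by discs $B$ whose radii $r_B$ are comparable to the values of $\varrho$ on $2B$. We choose them so that the discs $2B$ have bounded overlap, and so that either $2B\subset F$, or $B$ is centred on $\partial F$ and $2B$ meets $\partial F$ in a single almost straight arc. The local estimates for the Stokes system (cf. \cite[Sections IV.4 and IV.5]{Ga}), rescaled to $B$, read
\[
\|\nabla^2z\|_{L^2(B\cap F)}+\|\nabla p\|_{L^2(B\cap F)}\le C\big(\|\tilde g\|_{L^2(2B\cap F)}+r_B^{-1}\|\nabla z\|_{L^2(2B)}+r_B^{-2}\|z\|_{L^2(2B)}\big).
\]
Summing the squares and using \eqref{weighted} gives the first bound in \eqref{st1}. It also shows that the numbers
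\[
A_B=\|\nabla^2z\|^2_{L^2(B\cap F)}+r_B^{-2}\|\nabla z\|^2_{L^2(B)}
\]
have sum at most $C\|g\|^2$. The rescaled Ladyzhenskaya and trace inequalities give
\[
\int_B|\nabla z|^4\le C\|\nabla z\|^2A_B,\qquad \int_{B\cap K^\delta}|\nabla z|^2\le C\delta\,r_BA_B .
\]
The second one is trivial when $\delta\ge cr_B$. Summing over $B$ proves the rest of \eqref{st1}, and \eqref{st2}.

Finally, let $\sigma=\mu(\nabla w+\nabla w^T)-pI$, with $p$ normalized as in Lemma \ref{trace}. That lemma gives
\[
\|\varrho^{-1/2}\sigma\|_{L^2(F)}+\|\sigma\|_{L^2(\partial F)}\le C\|g\| .
\]
Since $w$ is rigid on $K$, we have $a(w,\phi)=\int_F\sigma:\nabla\phi$ for $\phi\in V$. We integrate by parts, cutting off the $\epsilon$-neighbourhoods of the contact points. The error tends to zero with $\epsilon$, because $\varrho^{-1/2}|\sigma||\phi|$ is integrable. Hence
\[
a(w,\phi)-(g,\phi)=-\int_{\partial F}\sigma n\cdot\phi\,ds-\int_{K\cap\Omega}g\cdot\phi\,dx,
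\]
which proves \eqref{st3}. Every step is either local or stable under bi-Lipschitz changes of the domain, so the constants are uniform.
\end{proof}

\section{The thickness equation and the limit problem}\label{S3}

In this section we consider a weak solution on $[0,T)$, with $T\le\infty$, such that
\begin{equation}\label{standing}
\operatorname*{ess\,sup}_{t<T}\|u\|+\int_0^T\big(\|\nabla u\|+\|\nabla u\|^2\big)dt<\infty .
\end{equation}
This is automatic if $T$ is finite. The velocities $\xi_i$ are integrable, so the bodies converge as $t\to T$ to bodies $S_i(T)$ with disjoint interiors. All times below are close to $T$. Constants may depend on the solution, but not on these times.

Let $P\in S_i(T)\cap S_j(T)$ be a contact point, not yet known to be quadratic. We attach the coordinates \eqref{chart} to the body $S_i$. In the square we then have
\[
S_i(t)=\{y\le\eta(x)\},\qquad S_j(t)=\{y\ge\gamma(x,t)\},\qquad h=\gamma-\eta>0 .
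\]
The thickness $h(\cdot,t)$ is bounded in $C^3$ and converges to $h_*$ in $C^2$.

Given a rigid field $\xi$ with stream function $\Pi$, we define the flux $q(x)=\Pi(x,\gamma(x,t))$. It is determined by $\xi$ up to a constant. We also define
\begin{equation}\label{NP}
N_P(t,\xi)^2=\min\int_{-R}^R\Big(\frac{q^2}{h^3}+\frac{|\xi(x,\gamma)|^2}{h}\Big)dx,
\end{equation}
where the minimum is taken over that constant. If $\xi=\xi_j(t)-\xi_i(t)$ is the true relative velocity, then the graph of $\gamma$ is transported by $\xi=(\partial_y\Pi,-\partial_x\Pi)$. This gives the thickness equation
\begin{equation}\label{thickness}
\partial_th+\partial_xq=0 .
\end{equation}

\begin{lem}\label{layer}
For every $\phi\in V(t)$ we have
\begin{equation}\label{Nbound}
N_P(t,\xi_j[\phi]-\xi_i[\phi])\le C\|\nabla\phi\| .
\end{equation}
Suppose moreover that $h(\cdot,t)\le\bar h$ on $I=[x_0-\ell,x_0+\ell]\subset[-R,R]$, with $\ell$ small. Then for every rigid $\xi$,
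\begin{align}
|\xi|&\le C\big(\bar h^{3/2}\ell^{-5/2}+\bar h^{1/2}\ell^{-1/2}\big)N_P(t,\xi),\label{lay1}\\
|q^{(l)}(x_0)|&\le C\,\bar h^{3/2}\ell^{-l-1/2}N_P(t,\xi)+C\ell^{3-l}|\xi|,\qquad l=1,2,3.\label{lay2}
\end{align}
\end{lem}
\begin{proof}
Let $\Psi$ be the stream function of $\phi-\xi_i[\phi]$ which vanishes on $S_i(t)$. On $S_j(t)$ it is a stream function of $\xi_j[\phi]-\xi_i[\phi]$. Taylor's formula in $y$ gives, for almost every $x$,
\[
\frac{\Psi(x,\gamma)^2}{h^3}+\frac{|\nabla\Psi(x,\gamma)|^2}{h}\le2\int_\eta^\gamma|\nabla^2\Psi|^2dy .
\]
This proves \eqref{Nbound}.

For the other bounds we take the minimizing $q$ in \eqref{NP}. We have $|q'''|\le C|\xi|$, which gives \eqref{lay2} for $l=3$. The second order Taylor polynomial of $q$ at $x_0$ therefore has norm at most $\bar h^{3/2}N_P+C\ell^{7/2}|\xi|$ in $L^2(I)$. All norms on quadratic polynomials are equivalent, so rescaling $I$ yields \eqref{lay2} for $l=1,2$. In the same way,
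\[
|\xi(x_0,\gamma(x_0))|\le C\bar h^{1/2}\ell^{-1/2}N_P+C\ell|\xi| .
\]
By \eqref{Pi} we have $q''=\omega(1+\gamma_x^2)+\gamma_{xx}\,\partial_y\Pi$. Hence $|\xi|\le C|q''(x_0)|+C|\xi(x_0,\gamma(x_0))|$. We insert the previous bounds and absorb the term $C\ell|\xi|$ to get \eqref{lay1}.
\end{proof}

\begin{prop}\label{quadratic}
Under the assumption \eqref{standing}, all the contacts at time $T$ are quadratic.
\end{prop}
\begin{proof}
Suppose that $h_*''(0)=0$. Then the positive function
\[
\Lambda(t)=h(0,t)^2+|h_x(0,t)|^3+h_{xx}(0,t)^6
\]
tends to zero as $t\to T$. Put $\ell=\Lambda^{1/6}$. By Taylor's formula, $h\le C\ell^3$ on $[-\ell,\ell]$. We apply Lemma \ref{layer} with $\phi=u$, $\xi=\xi_j-\xi_i$ and $\bar h=C\ell^3$. It gives
\[
|\xi|\le C\ell\|\nabla u\|,\qquad |q^{(l)}(0)|\le C\ell^{4-l}\|\nabla u\|,\quad l=1,2,3 .
\]
The time integral of \eqref{thickness} is an identity in $C^2([-R,R])$. Thus $\Lambda$ is locally absolutely continuous, and
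\[
|\Lambda'|\le C\big(\ell^3|q'(0)|+\ell^4|q''(0)|+\ell^5|q'''(0)|\big)\le C\|\nabla u\|\,\Lambda .
\]
Since $\|\nabla u\|$ is integrable, $\Lambda$ cannot tend to zero. This is a contradiction.
\end{proof}

There are therefore finitely many contact points. Suppose that there is at least one. For $t_0$ close to $T$ we define
\begin{equation}\label{lambda}
N(t)=\sum_PN_P\big(t,\xi_j(t)-\xi_i(t)\big),\qquad \lambda=\int_{t_0}^TN(t)\,dt,
\end{equation}
where $i$ and $j$ denote the two bodies that meet at $P$. By \eqref{Nbound} and \eqref{standing}, $\lambda\to0$ as $t_0\to T$.

\begin{prop}\label{small}
We have $\lambda>0$. If $S_i(T)$ and $S_j(T)$ lie in the same cluster, then for almost every $t\in[t_0,T)$,
\begin{equation}\label{relative}
|\xi_j(t)-\xi_i(t)|\le C\lambda N(t),
\end{equation}
and for every $t\in[t_0,T)$ and every $\phi\in V(t)$,
\begin{equation}\label{relative2}
|\xi_j[\phi]-\xi_i[\phi]|\le C\lambda\|\nabla\phi\| .
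\end{equation}
\end{prop}
\begin{proof}
Two bodies of a cluster are joined by a chain of contacts, so it suffices to consider one contact point $P$. Let $h_0(t)>0$ be the minimum of $h(\cdot,t)$. It is attained at a point $x_0(t)$ which tends to $0$. We have $h\le Ch_0$ for $|x-x_0|\le h_0^{1/2}$. Lemma \ref{layer}, with $\ell=h_0^{1/2}$ and $\bar h=Ch_0$, gives for every rigid $\xi$
\begin{equation}\label{staro}
|\xi|\le Ch_0^{1/4}N_P(t,\xi),\qquad |q'(x_0)|\le Ch_0^{3/4}N_P(t,\xi).
\end{equation}
The function $h_0$ is locally Lipschitz, and $h_0'(t)=\partial_th(x_0(t),t)$ almost everywhere. By \eqref{thickness} and \eqref{staro}, $|(h_0^{1/4})'|\le CN$. Since $h_0\to0$ as $t\to T$, we obtain
\[
0<h_0(t)^{1/4}\le C\lambda\qquad\text{for }t_0\le t<T .
\]
The assertions now follow from \eqref{staro} and \eqref{Nbound}.
\end{proof}

\subsection{Formulation of the Welded Problem}\label{welded}

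This construction makes sense whether or not there are contacts at time $T$. Let $K_k$ be the clusters at time $T$. In each one we select a reference body $S_{i_k}$, which we take to be a fixed body if the cluster contains one. We set
\[
b(t)=\sum_kE_k\xi_{i_k}(t).
\]
This field is divergence free, and $\|b\|_{C^3}\le C\|u\|$. By \eqref{standing}, this norm is bounded and integrable in time.

Let $\Phi_t$ be the flow of $b$, normalized by $\Phi_T=\mathrm{id}$. It preserves area and maps $\Omega$ onto itself. For $t$ close to $T$, it agrees on a fixed neighbourhood of $K_k$ with the rigid motion of $S_{i_k}$. We call $K_k(t)=\Phi_t(K_k)$ the \textit{welded clusters}. Let $K(t)$, $F(t)$ and $W(t)$ be the corresponding objects of Section \ref{S2}. Proposition \ref{stokes} applies to them with constants independent of $t$.

For a field $\hat w$ we define $w=\Phi_{t*}\hat w$ by $w\circ\Phi_t=(\nabla\Phi_t)\hat w$. On stream functions this is composition with $\Phi_t^{-1}$. Hence $\Phi_{t*}$ maps $W(T)$ onto $W(t)$, with uniform bounds in $L^2$ and in $H^1$ for the map and its inverse. We write $\cL w=\Phi_{t*}\partial_t\hat w$. Then
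\begin{equation}\label{Lie}
\cL w=\partial_tw+b\cdot\nabla w-w\cdot\nabla b,\qquad Dw=\cL w+(u-b)\cdot\nabla w+w\cdot\nabla b .
\end{equation}

The \textit{Welded Problem} consists in finding $w(t)\in W(t)$ such that, for almost every $t$,
\begin{equation}\label{WP}
(\rho Dw,\phi)+a(w,\phi)=(\rho f,\phi)\qquad\text{for all }\phi\in W(t).
\end{equation}
The density, the operator $D$ and the positions of the clusters are taken from the given solution. Thus \eqref{WP} is linear in $w$.

\section{Global well posedness of the fluid--solid problem}\label{S4}

\begin{thm}\label{main}
Let the container and the bodies be of class $C^3$, with $d(0)>0$. Let $u_0\in H(0)$ and $f\in L^2_{loc}([0,\infty);L^2(\Omega))$. Then the following statements hold for \eqref{NS}--\eqref{Newton}.
\begin{itemize}
\item[i.] Every weak solution on a bounded interval $[0,T)$ satisfies $\inf_{t<T}d(t)>0$. In particular, there is a weak solution on $[0,\infty)$, and no collision ever takes place.
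\item[ii.] Every weak solution is strong for positive times. On compact intervals of $t>0$ we have $u\in H^1_tL^2\cap L^\infty_tV$, and $\nabla^2u$ and $\nabla p$ are square integrable in the fluid. If $u_0\in V(0)$, this holds up to $t=0$.
\item[iii.] If $e^{\beta_0t}f\in L^2(0,\infty;L^2)$ for some $\beta_0>0$, in particular if $f=0$, then every weak solution on $[0,\infty)$ satisfies $\inf_{t\ge0}d(t)>0$, and the bodies converge as $t\to\infty$.
\item[iv.] If $f\in L^2_{loc}([0,\infty);W^{1,\infty}(\Omega))$, the weak solution is unique.
\end{itemize}
\end{thm}

The proof requires some auxiliary results.

\subsection{Solvability of the Welded Problem}

We keep the setting of Section \ref{S3}. For $\beta\ge0$ we write
\[
\|G\|_\beta^2=\int_{t_0}^Te^{2\beta(t-t_0)}\|G(t)\|^2dt .
\]

\begin{prop}\label{solve}
Let $\beta\ge0$ be small, let $t_0$ be close to $T$, and suppose that $\|f\|_\beta<\infty$. For every $w_0\in W(t_0)$ there is a solution $w\in L^\infty(t_0,T;V)$ of \eqref{WP} with $w(t_0)=w_0$, such that the function
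\[
\Theta=\|f\|+\|\cL w\|+\|\nabla w\|+\|u\|_{L^4}\|\nabla w\|_{L^4}
\]
satisfies
\begin{equation}\label{Theta}
\int_{t_0}^Te^{2\beta(t-t_0)}\Theta^2dt\le C\big(\|\nabla w_0\|^2+\|f\|_\beta^2\big).
\end{equation}
\end{prop}
\begin{proof}
We first solve
\begin{equation}\label{aux}
(\rho\cL w,\phi)+a(w,\phi)=(G,\phi)\quad\text{for all }\phi\in W(t),\qquad w(t_0)=w_0 .
\end{equation}
We use Galerkin's method, with a basis of $W(T)$ transported by $\Phi_{t*}$. The form $a(\Phi_{t*}\cdot,\Phi_{t*}\cdot)$ is symmetric and coercive, and its time derivative is bounded by $C\|b\|_{C^2}$. Testing the Galerkin equations with $\cL w$ and with $w$ gives
\[
\frac{d}{dt}a(w,w)+c\|\cL w\|^2\le C\|b\|_{C^2}\,a(w,w)+C\|G\|^2,\qquad \|\nabla w\|\le C\big(\|\cL w\|+\|G\|\big).
\]
The second inequality allows us to insert the weight $e^{2\beta(t-t_0)}$ in the first, provided that $\beta$ is small. Since $\|b\|_{C^2}$ is integrable, Gr\"onwall's lemma gives uniform bounds, and a weak limit solves \eqref{aux}. We then apply \eqref{st1} at almost every time, with $g=G-\rho\cL w$. Altogether,
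\begin{equation}\label{auxbound}
[w]:=\big\|e^{\beta(t-t_0)}\nabla w\big\|_{L^\infty L^2\cap L^4L^4}+\|\nabla w\|_\beta+\|\cL w\|_\beta\le C\big(\|\nabla w_0\|+\|G\|_\beta\big).
\end{equation}

Let $Bw=\rho\,((u-b)\cdot\nabla w+w\cdot\nabla b)$. We have
\[
\|Bw\|_\beta\le C\big(\|u\|_{L^4(t_0,T;L^4)}+\|b\|_{L^2(t_0,T;C^1)}\big)[w].
\]
By \eqref{standing}, the factor in parentheses tends to zero as $t_0\to T$. Let $w^{(0)}$ solve \eqref{aux} with $G=\rho f$, and let $w^{(n+1)}$ solve it with zero initial value and $G=-Bw^{(n)}$. The series $\sum w^{(n)}$ converges geometrically in the norm $[\,\cdot\,]$. By \eqref{Lie} its sum solves \eqref{WP}, and \eqref{Theta} follows from \eqref{auxbound}.
\end{proof}

The next lemma is essentially known (cf. \cite{Ta,GS}). We include a proof which covers several bodies.

\begin{lem}\label{regular}
A weak solution on $[0,T)$ is continuous with values in $L^2$. It has the regularity stated in Theorem \ref{main} ii. on compact subintervals of $(0,T)$, and on those of $[0,T)$ if $u_0\in V(0)$. For almost every $t$,
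\begin{equation}\label{strong}
(\rho Du,\phi)+a(u,\phi)=(\rho f,\phi)\qquad\text{for all }\phi\in V(t).
\end{equation}
\end{lem}
\begin{proof}
Fix $T'<T$ and a short interval $[t_0,t_1]\subset[0,T']$. We carry out the construction of Section \ref{welded} with $t_1$ in place of $T$. Each body is now a cluster by itself, and $W(t)=V(t)$. The admissible length of the interval and the constants in Proposition \ref{solve} depend only on $T'$.

The function $\rho\circ\Phi_t$ does not depend on time. Hence the scalar product $m_t(\hat v,\hat\phi)=(\rho\Phi_{t*}\hat v,\Phi_{t*}\hat\phi)$ on $H(t_1)$ is Lipschitz in $t$. If $\phi=\Phi_{t*}\hat\phi$ with $\hat\phi\in V(t_1)$, then \eqref{weakform} gives
\begin{equation}\label{frozen}
\frac{d}{dt}m_t(\hat u,\hat\phi)=\big(\rho u,(u-b)\cdot\nabla\phi+\phi\cdot\nabla b\big)-a(u,\phi)+(\rho f,\phi).
\end{equation}
The right hand side belongs to $L^2_tV(t_1)'$. We use the Lions--Magenes lemma for a scalar product that is Lipschitz in time (cf. \cite[Section III.3]{Sh}). It states that if $\hat v\in L^2_tV(t_1)$ and $\frac{d}{dt}m_t(\hat v,\cdot)=J\in L^2_tV(t_1)'$, then $\hat v$ is continuous in $H(t_1)$ and
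\[
\frac{d}{dt}m_t(\hat v,\hat v)=2\langle J,\hat v\rangle-(\partial_tm_t)(\hat v,\hat v).
\]
In particular $u$ is continuous in $L^2$.

Now suppose that $u(t_0)\in V(t_0)$, which holds for almost every $t_0$. Let $w$ be given by Proposition \ref{solve} with $w_0=u(t_0)$, and let $v=u-w$. By \eqref{transport} and \eqref{frozen},
\[
\frac{d}{dt}m_t(\hat v,\hat\phi)=\big(\rho v,(u-b)\cdot\nabla\phi+\phi\cdot\nabla b\big)-a(v,\phi).
\]
The same lemma and Ladyzhenskaya's inequality give $\frac{d}{dt}(\rho v,v)\le C(1+\|u\|_{L^4}^4)(\rho v,v)$. Hence $u=w$. The regularity follows from Proposition \ref{solve} and \eqref{st1}.
\end{proof}

\subsection{Positivity of the distance between the bodies}

Suppose that \eqref{standing} holds and that there is a contact at time $T$. Let $\lambda$ be as in \eqref{lambda}. We integrate \eqref{relative} from $t$ to $T$ in the frame of the reference body. This shows that, for $t\in[t_0,T)$, the true body $S_i(t)$ and its welded copy $\Phi_t(S_i(T))$ differ by a rigid displacement which moves their points by less than
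\begin{equation}\label{delta}
\delta=C_0\lambda^2 ,
\end{equation}
with $C_0$ independent of $t_0$. The next two lemmas allow us to pass between $V(t)$ and $W(t)$ at a cost $O(\lambda)$.

\begin{lem}\label{residual}
Let $t\in[t_0,T)$, and let $w\in W(t)$ satisfy $a(w,\phi)=(g,\phi)$ for all $\phi\in W(t)$. Then
\[
|a(w,\phi)-(g,\phi)|\le C\lambda\|g\|\|\nabla\phi\|\qquad\text{for all }\phi\in V(t).
\]
\end{lem}
\begin{proof}
The left hand side does not change if we replace $\phi$ by $\phi'=\phi-\sum_kE_k\xi_{i_k}[\phi]$. The field $\phi'$ vanishes on the fixed bodies. Let $S=\Phi_t(S_i(T))\subset K_k(t)$ be the welded copy of a moving body. On $S$ we have
\[
\phi'=(\phi-\xi_i[\phi])+(\xi_i[\phi]-\xi_{i_k}[\phi]).
\]
The first term vanishes on $S_i(t)$, which contains $S\setminus(\partial S)^\delta$. We estimate it by Lemma \ref{strip} c), and the second term by \eqref{relative2}. This gives
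\[
\|\phi'\|_{L^2(K(t))}+\|\phi'\|_{L^2(\partial F(t))}\le C(\delta^{1/2}+\lambda)\|\nabla\phi\| .
\]
We conclude by \eqref{st3} and \eqref{delta}.
\end{proof}

\begin{lem}\label{cutoff}
For $t\in[t_0,T)$ there is a linear operator $\cT:W(t)\to V$ with the following properties. The field $\cT w$ vanishes outside $K(t)^{2\delta}\setminus K(t)$. The field $w-\cT w$ belongs to $V(t)$, and it equals the same rigid field on any two bodies that lie in the same cluster at time $T$. Moreover $\cL\cT=\cT\cL$, and for $r=2,4$,
\begin{equation}\label{Tbounds}
\|\cT w\|\le C\min\{\|w\|,\delta\|\nabla w\|\},\qquad \|\nabla\cT w\|_{L^r}\le C\|\nabla w\|_{L^r(K(t)^{2\delta}\setminus K(t))}+C\delta^{1/r}\|w\| .
\end{equation}
\end{lem}
\begin{proof}
Let $\psi$ be a stream function of $w$. It is continuous and $K_k(t)$ is connected. Therefore $\psi$ coincides on $K_k(t)$ with a single polynomial $\Pi_k$ of the form \eqref{Pi}. Let $\chi_k$ be a cut-off function which moves rigidly with $K_k(t)$, equals $1$ on $K_k(t)^\delta$, is supported in $K_k(t)^{2\delta}$, and satisfies $|\nabla^l\chi_k|\le C\delta^{-l}$ for $l\le2$. We define
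\[
\cT w=\sum_k\nabla^\perp\big(\chi_k(\psi-\Pi_k)\big).
\]
Then $w-\cT w=\nabla^\perp\Pi_k$ on $K_k(t)^\delta$, and this set contains the true bodies of the cluster. The function $\psi-\Pi_k$ and its gradient vanish on each body of $K_k(t)$. Applying Lemma \ref{strip} b) to both, and using that the rigid field $\nabla^\perp\Pi_k$ has size at most $C\|w\|$, we obtain \eqref{Tbounds}. In particular $\cT$ extends to the closure of $W(t)$ in $L^2$. Finally, $\Phi_t$ is rigid near each cluster, so $\Phi_{t*}^{-1}\cT\Phi_{t*}$ does not depend on $t$. This means that $\cL\cT=\cT\cL$.
\end{proof}

We can now compare the flow with the Welded Problem.

\begin{prop}\label{key}
Suppose that \eqref{standing} holds and that there is a contact at time $T$. Let $\beta\ge0$ be small, with $\|f\|_\beta<\infty$. Then, for almost every $t_0$ close to $T$,
\begin{equation}\label{keyineq}
\int_{t_0}^Te^{2\beta(t-t_0)}N(t)^2dt\le C\lambda^2\big(\|\nabla u(t_0)\|^2+\|f\|_\beta^2\big),
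\end{equation}
where $C$ does not depend on $t_0$.
\end{prop}
\begin{proof}
Take $t_0$ with $u(t_0)\in V(t_0)$. Let $w_0$ be the projection of $u(t_0)$ onto $W(t_0)$ which is orthogonal for $a$. Then $\|\nabla w_0\|\le\|\nabla u(t_0)\|$. Put $g_0=u(t_0)-w_0$, and let $z\in W(t_0)$ solve $a(z,\phi)=(g_0,\phi)$ for all $\phi\in W(t_0)$. We have $(g_0,w_0)=a(z,w_0)=a(z,u(t_0))$. Hence Lemma \ref{residual} gives
\[
\|g_0\|^2=(g_0,u(t_0))-a(z,u(t_0))\le C\lambda\|g_0\|\|\nabla u(t_0)\| .
\]

Let $w$ be the solution of Proposition \ref{solve} with this initial value, and define
\[
v=u-w+\cT w .
\]
By the last estimate and \eqref{Tbounds},
\begin{equation}\label{initial}
\|v(t_0)\|\le C\lambda\|\nabla u(t_0)\| .
\end{equation}
By Lemma \ref{cutoff}, $v(t)$ belongs to $V(t)$, and at each contact it has the same relative rigid velocity as $u$. Thus \eqref{Nbound} implies
\begin{equation}\label{Nv}
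N(t)\le C\|\nabla v(t)\| .
\end{equation}

Let $g=\rho(f-Dw)$. Equation \eqref{WP} says that $a(w,\phi)=(g,\phi)$ on $W(t)$, and \eqref{Lie} gives $\|g\|\le C\Theta$. We take $\phi=v$ in \eqref{strong}. Using \eqref{transport}, we obtain
\begin{equation}\label{energy}
\frac12\frac{d}{dt}(\rho v,v)+\mu\|\nabla v\|^2=\big[(g,v)-a(w,v)\big]+a(\cT w,v)+(\rho D\cT w,v)=:J_1+J_2+J_3 .
\end{equation}
Lemma \ref{residual} gives $|J_1|\le C\lambda\Theta\|\nabla v\|$. By \eqref{Tbounds} and \eqref{st2} we have $\|\nabla\cT w\|\le C\delta^{1/2}\Theta$, so $J_2$ obeys the same bound. To estimate $J_3$ we write
\[
D\cT w=\cT\cL w+(u-b)\cdot\nabla\cT w+\cT w\cdot\nabla b .
\]
By \eqref{Tbounds}, the $L^2$ norm of this field is at most $C\Theta$. It is supported in $K(t)^{2\delta}\setminus K(t)$. On that set the $L^2$ norm of $v$ is at most $C\delta^{1/2}\|\nabla v\|$, by Lemma \ref{strip} a). Hence $|J_3|\le C\lambda\Theta\|\nabla v\|$ as well, and \eqref{energy} yields
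\[
\frac{d}{dt}(\rho v,v)+\mu\|\nabla v\|^2\le C\lambda^2\Theta^2 .
\]
We multiply by $e^{2\beta(t-t_0)}$ and integrate. For small $\beta$, the term $2\beta(\rho v,v)$ is absorbed by Poincar\'e's inequality. Then \eqref{Theta}, \eqref{initial} and \eqref{Nv} give \eqref{keyineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\leavevmode

$(i)$ \textit{Absence of collisions.} Let $T<\infty$ and suppose that $\inf_{t<T}d(t)=0$. Then there is a contact at time $T$. By the Cauchy--Schwarz inequality and \eqref{keyineq} with $\beta=0$,
\[
\lambda^2\le(T-t_0)\int_{t_0}^TN^2dt\le C(T-t_0)\lambda^2\big(\|\nabla u(t_0)\|^2+\|f\|^2_{L^2(0,T;L^2)}\big).
\]
We can divide by $\lambda^2$, by Proposition \ref{small}. Thus, for almost every $t_0$ close to $T$,
\[
\|\nabla u(t_0)\|^2\ge\frac{1}{C(T-t_0)}-\|f\|^2_{L^2(0,T;L^2)} .
\]
This contradicts $u\in L^2(0,T;V)$. Global existence now follows from the result quoted after Definition \ref{weak}.

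\smallskip
$(ii)$ \textit{Regularity.} This is Lemma \ref{regular}.

\smallskip
$(iii)$ \textit{Infinite time.} We take $\phi=u$ in \eqref{strong} and use Poincar\'e's inequality. This shows that $e^{\beta t}u\in L^\infty(0,\infty;L^2)\cap L^2(0,\infty;V)$ for small $\beta\in(0,\beta_0]$. Hence \eqref{standing} holds with $T=\infty$, and the bodies converge. If the limit configuration had a contact, the Cauchy--Schwarz inequality and \eqref{keyineq} would give
\[
0<\lambda^2\le\frac{1}{2\beta}\int_{t_0}^\infty e^{2\beta(t-t_0)}N^2dt\le C\lambda^2\big(\|\nabla u(t_0)\|^2+\|f\|_\beta^2\big)
\]
for almost every large $t_0$. This is impossible, because $\|f\|_\beta\to0$ as $t_0\to\infty$ and $\|\nabla u\|^2$ is integrable.

\smallskip
$(iv)$ \textit{Uniqueness.} Let $u^1$ and $u^2$ have the same data. By Lemma \ref{regular} we can restart the solutions at any time, so it suffices to show that they agree for small $t$. For $l=1,2$ we construct $b^l$ and $\Phi^l_t$ as in Section \ref{welded}. We take each body as a cluster, use the same functions $\zeta_k$ for both solutions, and normalize by $\Phi_0^l=\mathrm{id}$. Write $u^l=\Phi^l_{t*}\hat u^l$. Both $\hat u^l$ take values in $V(0)$, and $\rho^l\circ\Phi^l_t=\rho(0)$. The field $b^l$ is linear in the rigid parts of $u^l$. Therefore \eqref{strong} and \eqref{Lie} give
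\[
m^l(\partial_t\hat u^l,\phi)+a^l(\hat u^l,\phi)+c^l(\hat u^l,\hat u^l,\phi)=(f^l,\phi)\qquad\text{for all }\phi\in V(0).
\]
Here $m^l$ is a scalar product on $H(0)$ which is Lipschitz in time, $a^l$ is coercive on $V(0)$, and $c^l$ is trilinear with
\[
|c^l(v,w,\phi)|\le C\|v\|_{L^4}\|\nabla w\|\|\phi\|_{L^4} .
\]
In the corresponding norms, these forms are Lipschitz functions of $\Phi^l_t\in C^2$. So is $f^l=\rho(0)(\nabla\Phi^l_t)^Tf\circ\Phi^l_t$, with constant $C\|f\|_{W^{1,\infty}}$.

Let $v=\hat u^1-\hat u^2$ and $M(t)=\sup_{s\le t}\|v(s)\|$. We have $\|b^1-b^2\|_{C^2}\le C(\|v\|+\|\Phi_t^1-\Phi_t^2\|_{C^1})$. By Gr\"onwall's lemma, $\|\Phi^1_t-\Phi^2_t\|_{C^2}\le CtM(t)$. We subtract the two equations, test with $v$, and use the inequalities of Ladyzhenskaya and Young. The result is
\[
\frac{d}{dt}m^1(v,v)\le C\big(1+\|\nabla u^1\|^2+\|\nabla u^2\|^2+\|f\|_{W^{1,\infty}}+t\|\partial_t\hat u^2\|\big)M^2 .
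\]
It remains to check that $t\|\partial_t\hat u^2\|$ is integrable near $0$. Given a small $s$, choose $t_0\in(s/2,s)$ with $\|\nabla u^2(t_0)\|^2\le C/s$. On $[t_0,2s]$ the field $u^2$ is the solution of Proposition \ref{solve}, by the proof of Lemma \ref{regular}. Hence $\int_s^{2s}\|\partial_t\hat u^2\|^2dt\le C/s$, and so $\int_s^{2s}t\|\partial_t\hat u^2\|\,dt\le Cs$. Summing over dyadic $s$ proves the integrability. Since $M(t)\to0$ as $t\to0$, Gr\"onwall's lemma gives $M=0$. Then $\Phi^1=\Phi^2$ and $u^1=u^2$.
\end{proof}

\begin{rem}
The argument closes because the two exponents in \eqref{staro} add up to $1$. Thus the same quantity $h_0^{1/4}$ is bounded by $C\lambda$ and controls all the relative velocities, including sliding and rolling. In three dimensions the resistance to sliding is only logarithmic in the gap, which is consistent with the collision found in \cite{HT}.
\end{rem}

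\subsection{A collision in a container of class $C^{1,\alpha}$}

The following example is a plane version of the grazing collision of \cite{HT}. We use the result of \cite{GH} that, for one body and boundaries of class $C^{1,\alpha}$, each $u_0\in V(0)$ gives a unique strong solution up to the first collision. This solution belongs locally to $H^1_tL^2\cap L^\infty_tV$ and satisfies \eqref{strong}.

\begin{prop}\label{rough}
For every $\alpha\in(0,1)$ there are a container of class $C^{1,\alpha}$, a disc inside it and a velocity $u_0\in V(0)$ such that, with $f=0$, the disc touches the boundary in finite time.
\end{prop}
\begin{proof}
We may assume that $\alpha>1/2$. Let $\Omega$ be a large disc from which two obstacles have been removed, symmetrically with respect to the $x_2$ axis. The obstacles meet the closed unit disc only at $(\pm1,0)$. Near these points they are given by $|x_1|\ge1+|x_2|^{1+\alpha}$, and elsewhere they are smooth. The moving body is a disc of radius $1$ and mass $m\ge\pi$, centred at $(0,s)$ with $s>0$ small. Near $(1,0)$ its boundary is $x_1=\gamma(x_2)=(1-(x_2-s)^2)^{1/2}$, and the gap is
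\[
h=1+|x_2|^{1+\alpha}-\gamma\ge c\,\big(|x_2|^{1+\alpha}+s^2\big).
\]

Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Near $(1,0)$ we put
\[
\psi_s=1+(x_1-1)\,\chi\Big(\frac{x_1-\gamma}{h}\Big),
\]
and we extend it as an odd function of $x_1$. Away from $(\pm1,0)$ the solids are uniformly separated. By a partition of unity we can therefore complete $\psi_s$, with uniform bounds there, to a function equal to $x_1$ on the disc, to $\pm1$ on the obstacles and to $0$ near the outer wall. Then $\phi_s=\nabla^\perp\psi_s$ equals $(0,-1)$ on the disc.

In the gap we have $|x_1-1|\le h$. Hence $|\phi_s|\le C$ and $|\nabla\phi_s|+|\partial_s\phi_s|\le C(h^{-1}+|x_2|^{\alpha-1})$. Since $\alpha>1/2$, it follows that $\phi_s\in V$ and
\[
\|\nabla\phi_s\|^2+\|\partial_s\phi_s\|^2\le C+C\int\frac{dx_2}{h}\le Cs^{-2\alpha/(1+\alpha)} .
\]
Since $\alpha<1$, the integral of the right hand side over $(0,s_0)$ is a finite number $\epsilon^2$, which tends to zero with $s_0$.

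We start from $s=s_0$ with $u_0=\phi_{s_0}$. By uniqueness the solution is symmetric, so the disc translates with centre $(0,s(t))$, and $s'(0)=-1$. The energy identity gives
\[
\|u\|^2_{L^\infty L^2}+\|\nabla u\|^2_{L^2L^2}+\|u\|^2_{L^4L^4}\le Cm,
\]
with $C$ independent of $m$ and $s_0$. For $\phi=\phi_{s(t)}$, \eqref{transport} and \eqref{strong} give $\frac{d}{dt}(\rho u,\phi)=(\rho u,D\phi)-a(u,\phi)$. On the disc we have $D\phi=0$, and the disc contributes $-ms'$ to $(\rho u,\phi)$.

As long as $s'\le-1/2$ and there is no contact, we can use $s$ as the variable of integration in the norms of $\phi$. We obtain
\[
m\,|s'(t)+1|\le C\sqrt m+Cm\epsilon .
\]
If $s_0$ is small and $m$ is large, this implies $|s'+1|\le1/4$. By continuity, $s'\le-3/4$ up to the first contact. Since the disc touches the obstacles when $s=0$, a contact takes place before time $2s_0$.
\end{proof}

\begin{rem}
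We do not know whether Theorem \ref{main} remains true for boundaries of class $C^{1,1}$ or $C^2$. The third derivative is essential in our proof of Proposition \ref{quadratic}.
\end{rem}

\end{document}
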